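\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ra}{\rightarrow}
\newcommand{\mo}{\mathcal{O}}
\newcommand{\mf}{\mathcal{F}}
\newcommand{\mg}{\mathcal{G}}
\newcommand{\me}{\mathcal{E}}
\newcommand{\mk}{\mathcal{K}}
\newcommand{\ml}{\mathcal{L}}
\newcommand{\mc}{\mathcal{C}}
\newcommand{\md}{\mathcal{D}}
\newcommand{\mh}{\mathcal{H}}
\newcommand{\mn}{\mathcal{N}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\ba}{\mathbb{A}}
\newcommand{\bz}{\mathbb{Z}}
\newcommand{\bq}{\mathbb{Q}}
\newcommand{\bc}{\mathbb{C}}
\newcommand{\fp}{\mathbb{F}_p}
\newcommand{\wc}{\widetilde{C}}
\newcommand{\wg}{\widetilde{g}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\End}{\operatorname{End}}
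\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\IC}{\operatorname{IC}}

\numberwithin{equation}{section}

\begin{document}
\title[The support theorem with arbitrary coefficients]{The support theorem with arbitrary coefficients for the moduli of 1-dimensional sheaves.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\pi:M(L,\chi)\ra|L|$ be the Hilbert-Chow morphism of a fine moduli space of 1-dimensional sheaves on a del Pezzo surface of degree at least 2. We prove that $R\pi_*\Lambda$ has no direct summand with proper support, for $\Lambda=\bz$ and for every field $\Lambda$. For $\Lambda=\bq$ this is the support theorem of Maulik-Shen and Yuan; our proof uses neither Ng\^o's theorem nor the decomposition theorem. It follows that $R\pi_*\bz$ becomes independent of $\chi$ after localization at any prime, so the integral cohomology of every fiber is independent of $\chi$. For curves of degree $d\geq3$ on $\p^2$ we show that $R\pi_*\bz$ itself determines $\pm\chi$ modulo $d$. We also show that the decomposition theorem for $\pi$ holds in every characteristic $p>d$, and fails when $p$ is an odd divisor of $d$.
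\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

\subsection{Motivations.}
All varieties are defined over $\bc$.

Let $M(d,\chi)$, with $(d,\chi)=1$, be the moduli space of stable sheaves on $\p^2$ of Euler characteristic $\chi$ whose supports are curves of degree $d$. It maps to the space of such curves by the Hilbert-Chow morphism $\pi$. The general fiber of $\pi$ is a Jacobian of dimension $g=\frac{(d-1)(d-2)}2$, while the fibers over reducible or non-reduced curves are singular and have many components.

The basic result on the topology of $\pi$ is the support theorem of Maulik and Shen \cite{MS1}:
\begin{equation}\label{ms}
R\pi_*\bq[N]\cong\bigoplus_{i=0}^{2g}\IC\big(\textstyle\bigwedge^i\mathbb{V}_{\bq}\big)[-i].
\end{equation}
Here $N$ is the dimension of the base, and $\mathbb{V}_{\Lambda}$ is the local system with fiber $H^1(C,\Lambda)$ over a smooth curve $C$. This theorem continues the work of Ng\^o \cite{Ngo} and Chaudouard-Laumon \cite{CL} on the Hitchin fibration, and Yuan \cite{Y1} extended it to all del Pezzo surfaces. Since $\chi$ does not appear on the right hand side, it implies $\chi$-independence. For instance, this is what allows Yuan \cite{Y2} to compute Betti numbers for a single value of $\chi$, and so to find the first relations among the generators of Pi and Shen \cite{PS}.

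With rational coefficients the subject is by now well developed. There are $\chi$-independence theorems for Higgs bundles and symplectic surfaces (\cite{KK}, \cite{DHKSV}), the cohomology ring of $M(d,\chi)$ is known to depend on $\chi$ (\cite{LMP}), and proofs of the GV/PT correspondence and of the $P=C$ conjecture for del Pezzo surfaces have appeared (\cite{Z1}, \cite{Z2}). The results with integral coefficients that we know of concern total spaces. Markman \cite{Mar} proved that $H^*(M(d,\chi),\bz)$ is torsion-free, and Higgs moduli spaces are studied in \cite{GS} and \cite{SZ}. They do not describe the complex $R\pi_*\bz$, or the cohomology of the singular fibers of $\pi$.

In this paper we ask what remains of (\ref{ms}) over $\bz$ and over $\fp$. Ng\^o's method meets two obstacles. It starts from the decomposition theorem, which turns out to be false for $\pi$ at some primes. It also needs the cohomology of a fiber to be free over the homology of an abelian variety, and over a curve of multiplicity $m$ the relevant action has stabilizers containing $m$-torsion. We give a different argument, which works at every prime.

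\subsection{Results \& Applications.}
Let $S$ be a del Pezzo surface with $K_S^2\geq2$, and let $L$ be a line bundle such that $B:=|L|$ contains a smooth connected curve. Let $n_L$ be the largest integer dividing $L$ in $\Pic(S)$. We call a pair $(H,\chi)$ of a polarization and an integer \textbf{generic} if $(n_L,\chi)=1$ and all $H$-semistable 1-dimensional sheaves with determinant $L$ and Euler characteristic $\chi$ are stable. On $\p^2$ this means $(d,\chi)=1$. Let $\pi:M\ra B$ be the Hilbert-Chow morphism of the moduli space of these sheaves. Our main theorem is the following.

\begin{thm}[Theorem \ref{main}]\label{intro1}
Let $(H,\chi)$ be generic. For any coefficient ring $\Lambda$, no non-zero direct summand of $R\pi_*\Lambda$ is supported on a proper closed subvariety of $B$.
\end{thm}

The first application is $\chi$-independence at every prime, including the primes which divide $n_L$.

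\begin{thm}[Theorem \ref{indep}]\label{intro2}
Let $\pi:M\ra B$ and $\pi':M'\ra B$ be given by generic pairs $(H,\chi)$ and $(H',\chi')$. Then
\[R\pi_*\bz_{(p)}\cong R\pi'_*\bz_{(p)}\quad\text{for every prime }p.\]
Hence for every morphism of varieties $T\ra B$ there is an isomorphism of graded groups $H^*(M\times_BT,\bz)\cong H^*(M'\times_BT,\bz)$. If $\chi'\equiv\pm\chi\pmod{n_L}$, then $R\pi_*\bz\cong R\pi'_*\bz$.
\end{thm}

The localization cannot be removed.

\begin{thm}[Theorem \ref{dep}]\label{intro3}
Let $M=M(d,\chi)$ and $M'=M(d,\chi')$, with $d\geq3$ and $\chi,\chi'$ coprime to $d$. Then $R\pi_*\bz\cong R\pi'_*\bz$ if and only if $\chi'\equiv\pm\chi\pmod d$.
\end{thm}

Finally, the whole of (\ref{ms}) holds in characteristic larger than $d$. Notice that this bound is linear in $d$, although the dimension of the fibers is quadratic.

\begin{thm}[Theorem \ref{dec}]\label{intro4}
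Let $M=M(d,\chi)$ with $(d,\chi)=1$. For every prime $p>d$ we have
\[R\pi_*\fp[N]\cong\bigoplus_{i=0}^{2g}\IC\big(\textstyle\bigwedge^i\mathbb{V}_{\fp}\big)[-i].\]
There is no such isomorphism if $p$ is odd and divides $d$.
\end{thm}

We do not treat del Pezzo surfaces of degree 1 or moduli spaces with strictly semistable sheaves, and Theorem \ref{intro4} leaves the other primes $p<d$ undecided.

To exclude a support $Z$ we take vanishing cycles with respect to a well chosen function vanishing on $Z$. Unless $Z$ parametrizes multiples $mC$ of immersed integral curves, there is such a function without critical points on $M$. The main case is $m\geq2$. There we use a period of a meromorphic 2-form on $S$. This function is Morse-Bott on $M$, and its critical locus consists of sheaves on a covering surface in which $C$ becomes smooth. We prove that the resulting vanishing cohomology is torsion-free, which reduces the question to one with rational coefficients.

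Several ingredients come from earlier work. Bounding supports by the differential of the map is the method of higher discriminants of Migliorini-Shende \cite{MiS}, applied to Higgs bundles in \cite{dCHM}. Detecting summands by intersection forms is standard for modular sheaves (see \cite{JMW}), and a vanishing theorem for such forms on Higgs moduli spaces is proved in \cite{Hei}. Our argument for $m=1$ is a topological version of Ng\^o's. Restriction to an anticanonical curve plays the role of the evaluation map in \cite{MS2}. For torsion-freeness we combine the degeneration of Donagi-Ein-Lazarsfeld \cite{DEL} with the diagonal argument of Beauville and Markman (\cite{Bea}, \cite{Mar}); compare \cite{GS}.

\subsection{Notations \& Conventions.}
\begin{itemize}
\item The surface $S$, the line bundle $L$ and a generic pair $(H,\chi)$ are fixed as above. We write $C_b$ for the curve given by $b\in B$, and $B^{\circ}\subset B$ for the open set of smooth curves. These curves have genus $g$, and $N:=\dim B=g-1-K_S.L$.
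\item A coefficient ring $\Lambda$ is a commutative noetherian ring of finite global dimension. Complexes of $\Lambda$-sheaves are bounded and constructible, for the classical topology. Tensor products of complexes are derived.
\item We put $\mk_{\Lambda}:=R\pi_*\Lambda$, and $\mk'_{\Lambda}:=R\pi'_*\Lambda$ for a second generic pair.
\item $\IC(-)$ is the intermediate extension from $B^{\circ}$, normalized to be perverse.
\item Analytic coherent sheaves on open subsets of $S$ with compact support are identified with algebraic sheaves on $S$ by GAGA.
\end{itemize}

\subsection{Plan of the paper.}
In Section 2 we compute the differential of $\pi$ (\S\ref{moduli}) and collect what we need about vanishing cycles (\S\ref{van}). In Section 3 we study $\pi$ near a general point of a subvariety of $B$. After a first reduction (\S\ref{red}) we treat integral curves (\S\ref{int}), multiples of smooth curves (\S\ref{mult}) and multiples of immersed curves (\S\ref{per}). Section 4 contains the proofs of the four theorems.

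\section{Preliminaries.}

\subsection{The differential of the Hilbert-Chow morphism.}\label{moduli}
The moduli space $M$ is smooth and projective of dimension $N+g$, and it carries a universal sheaf $\mathbb{E}$ (see \cite[\S4.5, \S4.6]{HL}). Over $B^{\circ}$ it is the relative Picard variety of degree $\chi+g-1$. All fibers of $\pi$ have dimension $g$ by \cite[Corollary 1.3]{Y1}. Hence $\pi^{-1}(B^{\circ})$ is dense in $M$, and the fibers are connected.

Let $\mf\in M$ have Fitting support $C_b$. Serre duality gives
\[T^*_{\mf}M=\Ext^1(\mf,\mf\otimes K_S),\qquad T^*_bB=H^0(\mo_{C_b}(C_b))^{\vee}=H^1(C_b,K_S).\]
A class $\xi\in H^1(C_b,K_S)$ defines a class
\[\xi\cdot\id_{\mf}\in H^1(\mathcal{H}om(\mf,\mf\otimes K_S))\subset\Ext^1(\mf,\mf\otimes K_S).\]

\begin{lemma}\label{diff}
(1) Up to a sign, $\pi^*\xi=\xi\cdot\id_{\mf}$ in $T^*_{\mf}M$.

(2) Let $\nu:\wc\ra C_b$ be the normalization of the reduced curve. If $\xi\cdot\id_{\mf}=0$, then $\nu^*\xi=0$ in $H^1(\wc,\nu^*K_S)$.
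\end{lemma}
\begin{proof}
(1) If $C_b$ is smooth, $d\pi$ is the edge map $\Ext^1(\mf,\mf)\ra H^0(\mathcal{E}xt^1(\mf,\mf))$, whose Serre dual is the edge map $\xi\mapsto\xi\cdot\id_{\mf}$. Both sides of (1) are morphisms of vector bundles $\pi^*T^*B\ra T^*M$. They agree on a dense open set, hence everywhere.

(2) Represent $\xi$ by an extension of $\mo_{C_b}$ by $K_S|_{C_b}$. It is locally split, and by assumption it splits after tensoring with $\mf$. So its pullback to $\wc$ splits after tensoring with the vector bundle $\nu^*\mf/\text{torsion}$, which has positive rank on each component. Taking the trace gives $\nu^*\xi=0$.
\end{proof}

Since $K_S^2\geq2$, the system $|-K_S|$ has no base points. Given $b$, choose a smooth curve $E\in|-K_S|$ which meets $(C_b)_{red}$ transversally at smooth points. Let $B'$ be a small ball around $b$ and let $U:=\pi^{-1}(B')$. Fix a non-zero holomorphic 1-form on the elliptic curve $E$, and for $q\in C_b\cap E$ let $z_q$ be its local primitive vanishing at $q$. For $\mf\in U$ we have
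\[H^0(\mf|_E)=\bigoplus_{q\in C_b\cap E}V_q,\]
where $V_q$ is the part supported near $q$. The $V_q$ are vector bundles on $U$, and multiplication by $z_q$ is an endomorphism $X_q$ of $V_q$. The eigenvalues of $X_q$ are the coordinates of the points near $q$ in which the support of $\mf$ meets $E$. In particular its characteristic polynomial is pulled back from $B'$.

\begin{lemma}\label{res}
For $\mf\in U$, the image of the derivative of $\mf\mapsto\mf|_E$,
\[T_{\mf}M\ra\Ext^1_E(\mf|_E,\mf|_E)=\bigoplus_q\End(V_q)/[\End(V_q),X_q],\]
is the hyperplane on which the sum of the traces is zero.
\end{lemma}
\begin{proof}
By the sequence $0\ra\mf\otimes K_S\ra\mf\ra\mf|_E\ra0$, the cokernel embeds into $\Ext^2(\mf,\mf\otimes K_S)=\Hom(\mf,\mf)^{\vee}=\bc$. On the other hand $\sum_q\tr X_q=0$ on $U$ by Abel's theorem.
\end{proof}

\subsection{Vanishing cycles and direct summands.}\label{van}
Let $f$ be a holomorphic function on a complex manifold $V$, possibly zero, and let $i_f$ be the inclusion of $f^{-1}(0)$. We shift the functors $\psi_f$ and $\phi_f$ so that they preserve perverse sheaves. They commute with proper direct images and with change of coefficients, and there is an exact triangle
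\begin{equation}\label{tri}
i_f^*P[-1]\ra\psi_fP\ra\phi_fP\ra i_f^*P.
\end{equation}
We use the following standard facts (see \cite[\S8.6, \S10.3]{KS}).
\begin{itemize}
\item[(V1)] $\psi_fP$ only depends on the restriction of $P$ to $\{f\neq0\}$. If $P$ is supported on $f^{-1}(0)$, then $\phi_fP=P$.
\item[(V2)] If $f$ has no critical points, then $\phi_f\Lambda=0$.
\item[(V3)] Suppose that the critical scheme $Y$ of $f$ is smooth and lies in $f^{-1}(0)$. Then the Hessian is non-degenerate on the normal bundle of $Y$. If this bundle has rank $2r$ and contains an isotropic subbundle of rank $r$, then $\phi_f\Lambda\cong\Lambda_Y[-2r]$.
\end{itemize}
In (V3) the Morse lemma gives a local system of rank one, and the isotropic subbundle trivializes it.

\begin{defn}
Let $i:Z\hookrightarrow V$ be a connected closed submanifold. A perverse sheaf $P$ is \textbf{strict along $Z$} if, on a dense open subset of $Z$, we have $\mh^j(i^*P)=0$ for $j\geq-\dim Z$ and $\mh^j(i^!P)=0$ for $j\leq-\dim Z$.
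\end{defn}

If $f|_Z=0$ and $\phi_fP=0$, then $i_f^*P[-1]\cong\psi_fP\cong i_f^!P[1]$ is perverse, so $P$ is strict along $Z$.

\begin{lemma}\label{crit}
Let $Q$ be a complex of $\bz$-sheaves on $V$. Assume that the perverse cohomology sheaves of $Q\otimes\bq$ are strict along $Z$, and that the cohomology sheaves of $i^*Q$ and $i^!Q$ are torsion-free on a dense open subset of $Z$. Then any direct summand of $Q\otimes\Lambda$ supported on $Z$ vanishes on a dense open subset of $Z$.
\end{lemma}
\begin{proof}
We work over the open subset where all the assumptions hold. Fix $n$, and let $Q'$ be the perverse truncation ${}^p\tau_{\leq n+\dim Z-1}(Q\otimes\bq)$. By strictness, $\mh^n(i^!Q')\ra\mh^n(i^!Q\otimes\bq)$ is surjective and $\mh^n(i^*Q')=0$. So the natural map
\[\mh^n(i^!Q)\ra\mh^n(i^*Q)\]
vanishes rationally. As all these sheaves are torsion-free, it vanishes integrally, and the corresponding map for $Q\otimes\Lambda$ is obtained from it by tensoring with $\Lambda$. But on a summand supported on $Z$ this map is an isomorphism.
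\end{proof}

\section{The Hilbert-Chow morphism along a subvariety.}
In this section $Z\subsetneq B$ is an irreducible closed subvariety and $b$ is a general point of $Z$. So $Z$ is smooth at $b$, the multiplicities of the components of $C_z$ are constant for $z\in Z$ near $b$, and the normalizations of these components form smooth families. We keep the notations $E$, $B'$, $U$, $X_q$ of \S\ref{moduli}, and shrink $B'$ whenever necessary.

\subsection{Reduction to multiples of immersed curves.}\label{red}

\begin{prop}\label{cases}
At least one of the following holds.
\begin{itemize}
\item[(A)] There is a holomorphic function $f$ on $B'$, vanishing on $Z$, such that $f\circ\pi$ has no critical points. In particular $\phi_f\mk_{\Lambda}=0$.
\item[(B)] We have $C_b=mC$ with $C$ integral, the normalization $\nu:\wc\ra S$ is an immersion, and $\dim Z=\wg-1-K_S.C$, where $\wg$ is the genus of $\wc$.
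\end{itemize}
\end{prop}
\begin{proof}
Suppose first that $C_b$ has at least two irreducible components, and let $C_1$ be one of them. Put $f:=\sum_{q\in C_1\cap E}\tr X_q$. As we move in $Z$, the component $C_1$ moves in its linear system, so $f|_Z=0$ by Abel's theorem. Every component meets $E$, so the sum runs over a non-empty proper subset of $C_b\cap E$. By Lemma \ref{res}, $f\circ\pi$ has no critical points.

Now let $C_b=mC$ and $w:=-K_S.C$. The map $\nu^*:H^1(C_b,K_S)\ra H^1(\wc,\nu^*K_S)$ is surjective, and its target has dimension $\wg-1+w$. If $\dim Z<\wg-1+w$, there is therefore a covector $\xi$ conormal to $Z$ with $\nu^*\xi\neq0$. Choose $f$ vanishing on $Z$ with $df_b=\xi$. By Lemma \ref{diff}, $f\circ\pi$ has no critical points on $\pi^{-1}(b)$, and (A) holds because $\pi$ is proper.

Finally let $\dim Z\geq\wg-1+w$. If $w=1$, the Hodge index theorem and $K_S^2\geq2$ give $C^2\leq0$, so $C$ is a $(-1)$-curve and (B) holds. Let $w\geq2$, and let $R$ be the ramification divisor of $\nu$. As $b$ is general, $T_bZ$ embeds into the space of sections of the normal sheaf of $\nu$ modulo torsion (a lemma of Arbarello-Cornalba, see \cite[\S2]{CH}). That is,
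\[\dim Z\leq h^0\big(\omega_{\wc}\otimes\nu^*K_S^{-1}(-R)\big).\]
The line bundle $\omega_{\wc}\otimes\nu^*K_S^{-1}$ has degree at least $2\wg$, so it is base point free with $h^0=\wg-1+w$. Hence $R=0$ and (B) holds.
\end{proof}

\subsection{Sheaves supported on integral curves.}\label{int}

\begin{prop}\label{integral}
Assume (B) with $m=1$. Then any direct summand $Q$ of $\mk_{\Lambda}|_{B'}$ supported on $Z$ vanishes at a general point of $Z\cap B'$.
\end{prop}
\begin{proof}
The codimension of $Z$ is $\delta:=g-\wg$, and $\delta\geq1$ because $Z\neq B$. By Sard's theorem, after moving $b$ in $Z$, there is a small $\delta$-dimensional ball $T$, transversal to $Z$ at $b$ and meeting $B^{\circ}$, such that $M_T:=\pi^{-1}(T)$ is a manifold. It has the same homology as the fiber $J:=\pi^{-1}(b)$, which is reduced and irreducible of dimension $g$ by \cite{AIK}. The restriction $Q|_T$ is supported at $b$. So it is enough to show that
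\begin{equation}\label{forget}
H^*_c(M_T,\Lambda)\ra H^*(M_T,\Lambda)
\end{equation}
is zero.

Let $W\subset S$ be a neighborhood of $C$ which retracts onto $C$. We may assume that it contains all the curves in $T$. Choose a subgroup $\Gamma\subset H^1(W,\bz)$ mapping isomorphically onto $H^1(\wc,\bz)$. The compact torus $A:=(\Gamma\otimes\mathbb{R})/\Gamma$ acts on $M_T$ by tensoring with flat unitary line bundles on $W$.

The universal sheaf on $M_T\times W$ has support proper over $M_T$. Using its localized second Chern class, we attach to $\gamma\in\Gamma$ the class
\[\gamma^{\sharp}:=\mathrm{pr}_{M_T*}\big(c_2(\mathbb{E})\cup\gamma\big)\in H^1(M_T,\bz).\]
Over a smooth curve $C_t$, the sheaf $\mathbb{E}$ is the direct image of a Poincar\'e bundle. So on an $A$-orbit in $\pi^{-1}(t)$, the value of $\gamma^{\sharp}$ on $\gamma'\in\Gamma=H_1(A,\bz)$ is, up to a sign,
\[\int_{C_t}\gamma\cup\gamma'=\int_{\wc}\gamma\cup\gamma'.\]
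This pairing is unimodular, and all orbit maps are homotopic since $M_T$ is connected. Hence every orbit map is split injective on $H_1(-,\bz)$, which forces the action to be free. By the Leray-Hirsch theorem, (\ref{forget}) is the tensor product of the identity of $H^*(A,\Lambda)$ with the map
\begin{equation}\label{forget2}
H^*_c(M_T/A,\Lambda)\ra H^*(M_T/A,\Lambda).
\end{equation}

Since $H^k(J,\Lambda)=0$ for $k>2g$ and $\dim A=2\wg$, the target of (\ref{forget2}) is zero in degrees $k>2\delta$. The source in degree $k$ is contained in $H^k_c(M_T,\Lambda)=H_{2g+2\delta-k}(J,\Lambda)$, which is zero for $k<2\delta$. For $k=2\delta$ this last group is generated by $[J]$. The class $[J]$ is pulled back from $H^{2\delta}_c(T,\Lambda)$, so its image in $H^{2\delta}(M_T,\Lambda)$ is pulled back from $H^{2\delta}(T,\Lambda)=0$. Therefore (\ref{forget2}) is zero.
\end{proof}

\subsection{Sheaves supported on a multiple of a smooth curve.}\label{mult}
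The next proposition will be applied to a surface which is not algebraic. The multiplicity of a sheaf supported on a curve $D$ is its length at the generic point, and its slope is its Euler characteristic divided by its multiplicity.

\begin{prop}\label{free}
Let $D$ be a smooth connected compact curve in a complex surface $X$ with $K_X.D<0$, and let $(m,\chi)=1$. Let $N_D$ be the moduli space of stable sheaves of multiplicity $m$ and Euler characteristic $\chi$ on the projective scheme $mD$. Then $H^*(N_D,\bz)$ is torsion-free.
\end{prop}
\begin{proof}
\emph{Step 1: a degeneration.} Let $I$ be the ideal of $D$. The algebra $\bigoplus_{n\in\bz}I^nt^{-n}$, with $I^n=\mo_X$ for $n\leq0$, defines the deformation to the normal cone $\mathcal{X}\ra\ba^1$. Its fiber at $t=0$ is the total space $X_0$ of $\mo_D(D)$. If $s$ is a local equation of $D$, then $y=s/t$ is a coordinate on $\mathcal{X}$. We let $\bc^*$ act so that $t$ has weight 1 and $y$ has weight $-1$.

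The subscheme $\md_k=\{y^k=0\}$ is flat over $\ba^1$ and finite over $kD\times\ba^1$. Let $\mn\ra\ba^1$ be the relative moduli space of stable sheaves with invariants $(m,\chi)$ on $\md_m$ (\cite{Sim}). It is equivariantly projective over $\ba^1$, and its fiber at $t=1$ is $N_D$. For a component $\Phi$ of the fixed scheme, let $\mn^+_{\Phi}$ be the locally closed subscheme of points whose limit under $\lambda\ra0$ lies in $\Phi$. These subschemes are the successive differences of a filtration of $\mn$ by closed subsets.

\emph{Step 2: the strata.} Let $\mg\in\Phi$, a sheaf on $X_0$. Stability and $K_X.D<0$ give
\[\Ext^2_{X_0}(\mg,\mg)=\Hom(\mg,\mg\otimes K_{X_0})^{\vee}=0.\]
So the infinitesimal deformations of $\mg$ in the fibers of $\mathcal{X}\ra\ba^1$ are pro-represented by a ring $R=\bc[[t,x_1,\dots,x_l]]$, and we can take the $x_j$ homogeneous. The completed local ring of $\mn$ is the quotient of $R$ defined by the condition that $y^m$ kills the universal deformation.

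The Fitting support of this deformation has a local equation $y^m+a_1y^{m-1}+\cdots+a_m$, where $a_j$ is a function on $D$ with values in $R$. It is $\bc^*$-invariant, so $a_j$ has weight $-j$. Therefore the condition holds automatically modulo the ideal generated by the elements of negative weight. This ideal defines the attracting locus. We conclude that the completed local ring of $\mn^+_{\Phi}$ at $\mg$ is the power series ring in $t$ and those $x_j$ which have weight $\geq0$.

In particular $\Phi$ is smooth and projective, with tangent space $\Ext^1(\mg,\mg)^{\bc^*}$. The scheme $\mn^+_{\Phi}$ is the spectrum of a non-negatively graded $\mo_{\Phi}$-algebra. By what we have shown, locally on $\Phi$ this is a polynomial algebra on homogeneous generators, one of which is $t$. Hence $N_{\Phi}:=\mn^+_{\Phi}\cap\{t=1\}$ is a bundle of affine spaces over $\Phi$.

\emph{Step 3: $H^*(\Phi,\bz)$ is torsion-free.} We follow \cite{Bea} and \cite{Mar}. Since $(m,\chi)=1$, there is an equivariant universal sheaf on $\Phi\times X_0$. Its weight spaces are vector bundles $\me_j$ on $\Phi\times D$, of ranks $r_j$. For $\mg,\mg'\in\Phi$ we have $\Ext^2(\mg,\mg')=0$, and $\Hom(\mg,\mg')^{\bc^*}$ is $\bc$ if $\mg=\mg'$ and zero otherwise. So $R\Hom(\mg,\mg')^{\bc^*}$ is a two-term complex of vector bundles on $\Phi\times\Phi$. Its degeneracy scheme is the diagonal, which has the expected codimension. Porteous' formula gives
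\[[\Delta_{\Phi}]=c_{\dim\Phi}\big(-R\Hom(\mg,\mg')^{\bc^*}\big).\]

In K-theory this complex is a sum, with signs, of the classes $R\Gamma(\me_j^{\vee}\otimes\me'_j)$ and $R\Gamma(\me_j^{\vee}\otimes\me'_{j-1}\otimes\mo_D(D))$. By the index theorem for families, $[\Delta_{\Phi}]$ is pulled back from $\mathcal{B}\times\mathcal{B}$, where $\mathcal{B}$ is a component of $\prod_j\mathrm{Map}(D,BU(r_j))$. The integral cohomology of $\mathcal{B}$ is free of finite rank in each degree (\cite[\S2]{AB}). So $[\Delta_{\Phi}]=\sum_k\alpha_k\times\beta_k$ with $\alpha_k,\beta_k\in H^*(\Phi,\bz)$. Every class $x$ then equals $\sum_k\pm(\int x\cup\alpha_k)\beta_k$, which is zero if $x$ is torsion.

\emph{Step 4.} By Steps 2 and 3, $H^k_c(N_{\Phi},\bz)$ is torsion-free and pure of weight $k$. Add the strata $N_{\Phi}$ one at a time, starting from a closed one. The connecting maps in the long exact sequences vanish rationally for reasons of weight. Their targets are torsion-free, so they vanish. The proposition follows by induction.
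\end{proof}

\subsection{The period function.}\label{per}

\begin{prop}\label{key}
Assume (B) with $m\geq2$. There is a holomorphic function $f$ on $B'$, vanishing on $Z$, and a closed submanifold $Y\subset U$ with the following properties.
\begin{itemize}
\item[(1)] $\phi_f\mk_{\Lambda}$ is the direct sum of shifts of the complexes $R\pi_*\Lambda_{Y_j}$, where the $Y_j$ are the components of $Y$.
\item[(2)] For $z\in Z\cap B'$, the group $H^*(Y\cap\pi^{-1}(z),\bz)$ is torsion-free.
\item[(3)] The perverse cohomology sheaves of $R\pi_*\bq_Y$ are strict along $Z\cap B'$.
\end{itemize}
\end{prop}

If $C$ is smooth, the construction gives $f=0$ and $Y=U$.

\begin{proof}
\emph{Step 1: a covering.} Attach pairwise distinct integers $n_x$ to the points $x\in\wc$ lying over singular points of $C$. The branch of $C$ at $x$ is smooth. Choose coordinates $(u,v)$ on a ball around $\nu(x)$, disjoint from $E$, in which this branch is $v=0$, and put
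\[\Sigma_x:=\{|u|=\epsilon,\ |v|<\epsilon'\},\qquad 0<\epsilon'\ll\epsilon.\]
Choose a neighborhood $W$ of $C$ in which the $\Sigma_x$ are disjoint closed real hypersurfaces. We may assume that all curves in $B'$ lie in $W$.

Cut $W\times\bz$ along the $\Sigma_x\times\bz$ and glue it again so that, crossing $\Sigma_x$ towards $\nu(x)$, one passes from the sheet $j$ to the sheet $j+n_x$. This is a $\bz$-covering $\kappa:\widehat{W}\ra W$. The immersion $\nu$ lifts to $\widehat{W}$: the disc around $x$ goes to the sheet $n_x$, and the rest of $\wc$ to the sheet 0. As the $n_x$ are distinct, the lift is an embedding. Call its image $D$. Then $\kappa^{-1}(C)$ is the union of the translates $D_j$ of $D$, and $D_j\cap\kappa^{-1}(E)$ is a non-empty subset of the sheet $j$.

For $t\in\bc^*$ let $\ml_t$ be the flat line bundle on $W$ with transition function $t^{n_x}$ across $\Sigma_x$. It has degree zero on every curve, so $\mf\mapsto\mf\otimes\ml_t$ is a holomorphic action of $\bc^*$ on $U$. Let $\zeta$ be the vector field generating it. The zero scheme of $\zeta$ is the fixed locus, which is smooth.

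\emph{Step 2: the function.} Let $\omega$ be a meromorphic 2-form on $S$ with divisor $-E$. It identifies $K_S$ with $\mo_S(-E)$. Let $\lambda_x$ be a holomorphic primitive of $\omega$ on the ball around $\nu(x)$. For $b'\in B'$ define
\[f(b'):=\frac1{2\pi\sqrt{-1}}\sum_xn_x\int_{C_{b'}\cap\Sigma_x}\lambda_x,\]
counting multiplicities. Near $\Sigma_x$ the curve $C_{b'}$ is finite and flat over an annulus in the $u$-plane, and we integrate the trace of $\lambda_x$ over the circle $|u|=\epsilon$. So $f$ is holomorphic. If $b'\in Z$, the cycle $C_{b'}\cap\Sigma_x$ is $m$ times the boundary of a holomorphic disc inside the ball. Hence $f|_Z=0$.

The constants $n_x$, placed on collars of the $\Sigma_x$, form a \v{C}ech cocycle of $\mo_W(-E)$. Let $\xi\in H^1(W,K_S)$ be its class. For a normal vector field $s$ along a smooth curve $C_{b'}$ we have
\[df(s)=\frac1{2\pi\sqrt{-1}}\sum_xn_x\int_{C_{b'}\cap\Sigma_x}\iota_s\omega,\]
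which up to a sign is the Serre pairing of $s$ with $\xi$. By continuity $df_{b'}=\pm\xi|_{C_{b'}}$ for all $b'\in B'$. By Lemma \ref{diff},
\begin{equation}\label{df}
d(f\circ\pi)_{\mf}=\pm\xi\cdot\id_{\mf}\in H^1(\mathcal{H}om(\mf,\mf(-E))).
\end{equation}
The inclusion $\mo_S(-E)\subset\mo_S$ induces a morphism $T^*M\ra TM$. It sends $\xi\cdot\id_{\mf}$ to the class of the cocycle $(n_x\id_{\mf})$ in $H^1(\mathcal{E}nd(\mf))$, and this class is $\zeta_{\mf}$. Therefore the critical scheme $Y$ of $f\circ\pi$ is a closed subscheme of the fixed locus.

\emph{Step 3: proof of (1).} Call $a$ a \emph{potential} of $\mf$ if it is an endomorphism of $\mf$ on $W\setminus\bigcup_x\Sigma_x$ which extends across each $\Sigma_x$ from both sides, the inner extension exceeding the outer one by $n_x\id$. A sheaf is fixed if and only if it has a potential. Since $\mf$ is simple, the potential is unique up to adding a scalar. By (\ref{df}), $\mf$ is a point of $Y$ if and only if it has a potential which is zero on $\mf|_E$.

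The bundles $\ml_t$ are trivialized along $E$, so the action lifts to the vector bundle $\End(\bigoplus_qV_q)$. At a fixed point it is conjugation by $t^{\pm a}$. Thus the points of $Y$ are the fixed points at which $\bc^*$ acts trivially on this bundle. That condition is open and closed in the fixed locus. Since the fixed locus is reduced, the scheme $Y$ is a union of its components, and is smooth.

After shrinking $B'$ we have $f\circ\pi=0$ on $Y$. The normal bundle of $Y$ has only non-zero weights, and the Hessian is invariant and non-degenerate. So the part of positive weight is isotropic of half the rank. Now (1) follows from (V3).

\emph{Step 4: proof of (2).} The construction of $D$ applies to every $z\in Z$ near $b$, so we only treat $z=b$. Let $\mf\in Y\cap\pi^{-1}(b)$, and let $a$ be its potential vanishing on $\mf|_E$. Then $\exp(2\pi\sqrt{-1}a)$ is a global automorphism of $\mf$, hence a scalar, hence the identity. So $a$ is semisimple with integer eigenvalues. Placing the eigensheaf with eigenvalue $j$ on the sheet $j$, we get a pure sheaf $\mg$ with compact support on $\widehat{W}$ such that $\kappa_*\mg=\mf$. Its support is a union of curves $D_j$, and it meets $\kappa^{-1}(E)$ only in the sheet 0. So $\mg$ is supported on $D$. It has multiplicity $m$, and it is stable because $\mf$ is.

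Conversely let $\mg\in N_D$. The grading by sheets is a potential $a$ of $\kappa_*\mg$ vanishing along $E$. The maximal destabilizing subsheaf of $\kappa_*\mg$ is preserved by the isomorphisms $t^a:\kappa_*\mg\cong\kappa_*\mg\otimes\ml_t$. So it is graded, and comes from a subsheaf of $\mg$. Hence $\kappa_*\mg$ is semistable, and is a point of $Y$.

Thus $\kappa_*:N_D\ra Y\cap\pi^{-1}(b)$ is a continuous bijection of compact Hausdorff spaces. We have $(m,\chi)=1$ because $m$ divides $n_L$, and $K_{\widehat{W}}.D=K_S.C<0$. So (2) follows from Proposition \ref{free}.

\emph{Step 5: proof of (3).} Fix $q\in C\cap E$. The bundle $V_q$ has rank $m$. Let $X^0$ be the traceless part of $X_q$. At a point $\mf\in Y$ the derivative in Lemma \ref{res} is equivariant, and $\bc^*$ acts trivially on its target. So its restriction to $T_{\mf}Y=(T_{\mf}M)^{\bc^*}$ has the same image. Hence $X^0$ defines a submersion from the frame bundle of $V_q|_Y$ to $\mathfrak{sl}_m$.

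The variety $\{(X,\ell)\in\mathfrak{sl}_m\times\p^{m-1}\mid X\ell\subset\ell\}$ is a vector bundle over $\p^{m-1}$. As $m\geq2$, the eigenvalue of $X$ on $\ell$ is a non-zero linear form on each of its fibers. It follows that
\[\widetilde{Y}:=\{(\mf,\ell)\mid\mf\in Y,\ \ell\subset V_q\text{ a line},\ X^0\ell\subset\ell\}\]
is a manifold, and that the eigenvalue $e:\widetilde{Y}\ra\bc$ has no critical points. The projection $\widetilde{Y}\ra Y$ is a proper map of degree $m$ between manifolds of the same dimension. So $R\pi_*\bq_Y$ is a direct summand of $\mathrm{pr}_{B'*}R\Pi_*\bq$, where $\Pi:=(\pi,e):\widetilde{Y}\ra B'\times\bc$.

By (V2), the vanishing cycles of $R\Pi_*\bq$ for the coordinate of $\bc$ are zero. So its perverse cohomology sheaves are strict along $Z\times\{0\}$. They are supported on the zero set of the characteristic polynomial of $X^0$. This set is finite over $B'$, and its part over $Z$ is $Z\times\{0\}$, because a curve in $Z$ meets $E$ in only one point near $q$. A finite direct image preserves perversity and commutes with both kinds of restriction. This proves (3).
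\end{proof}

\section{Proofs of the main theorems.}

\begin{thm}\label{main}
For any coefficient ring $\Lambda$, no non-zero direct summand of $\mk_{\Lambda}$ is supported on a proper closed subvariety of $B$.
\end{thm}
\begin{proof}
Let $Q$ be such a summand, and let $Z$ be an irreducible component of the closure of its support. Near a general point $b\in Z$, the complex $Q$ is supported on $Z$ and has non-zero stalks along $Z$. By (V1) it is a direct summand of $\phi_f\mk_{\Lambda}$ for every $f$ vanishing on $Z$. This excludes case (A) of Proposition \ref{cases}. Proposition \ref{integral} excludes case (B) with $m=1$.

In case (B) with $m\geq2$ take $f$ from Proposition \ref{key}, and let $i$ be the inclusion of $Z\cap B'$. By parts (1) and (2) of that proposition, the cohomology sheaves of $i^*\phi_f\mk_{\bz}$ are torsion-free. Each $R\pi_*\bz_{Y_j}$ is Verdier self-dual up to a shift. So the cohomology sheaves of $i^!\phi_f\mk_{\bz}$ are torsion-free on the dense open set where those of $i^*\phi_f\mk_{\bz}$ are locally constant. By part (3), Lemma \ref{crit} applies to $\phi_f\mk_{\bz}$, and we get a contradiction.
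\end{proof}

\begin{coro}\label{rigid}
Let $R$ be $\bz$ or $\bz_{(p)}$. Let $\alpha:\mk_R\ra\mk'_R$ and $\beta:\mk'_R\ra\mk_R$ be morphisms which are isomorphisms over $B^{\circ}$. Then both are isomorphisms.
\end{coro}
\begin{proof}
The stalks are finitely generated, so we may replace $R$ by one of its finite residue fields. Then $\End(\mk_R)$ is a finite-dimensional algebra. By Fitting's lemma $\mk_R=Q_0\oplus Q_1$, where $\beta\alpha$ is nilpotent on $Q_0$ and invertible on $Q_1$. The summand $Q_0$ vanishes on $B^{\circ}$, so $Q_0=0$ by Theorem \ref{main}. The same argument applies to $\alpha\beta$.
\end{proof}

We will construct morphisms from rational maps. Let $V\ra B$ and $V'\ra B$ be morphisms from smooth projective varieties, and let $\mu:V\dashrightarrow V'$ be a rational map over $B$ which is regular over $B^{\circ}$. Resolve its indeterminacy by $\widetilde{V}\ra V$, without changing anything over $B^{\circ}$. Pullback to $\widetilde{V}$ followed by the Gysin map to $V$ is a morphism $\mu^*$ between the direct images of $\bz$ on $B$. Over $B^{\circ}$ it is the usual pullback.

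\begin{thm}\label{indep}
For any two generic pairs $(H,\chi)$, $(H',\chi')$ and any prime $p$ we have $\mk_{\bz_{(p)}}\cong\mk'_{\bz_{(p)}}$. For any variety $T$ over $B$ we have $H^*(M\times_BT,\bz)\cong H^*(M'\times_BT,\bz)$. If $\chi'\equiv\pm\chi\pmod{n_L}$, then $\mk_{\bz}\cong\mk'_{\bz}$.
\end{thm}
\begin{proof}
Choose $k$ coprime to $pn_L$ with $k\chi\equiv\chi'\pmod{n_L}$. The integer $2(g-1)=L.(L+K_S)$ is divisible by $n_L$, and $k$ is odd if $n_L$ is even. So $n_L$ divides $(k-1)(g-1)$. As $\Pic(S)$ is unimodular, there is a line bundle $A$ on $S$ with
\[k(\chi+g-1)+A.L=\chi'+g-1.\]
Sending a line bundle $\ml$ on a smooth curve to $\ml^{\otimes k}\otimes A$ defines a rational map $\mu_k:M\dashrightarrow M'$. The $i$-th cohomology sheaves of $\mk_{\bz}$ and $\mk'_{\bz}$ over $B^{\circ}$ are both $\bigwedge^i\mathbb{V}_{\bz}$, and $\mu_k^*$ acts on them by $k^i$. This is a unit in $\bz_{(p)}$. By symmetry there is a similar morphism in the other direction, and Corollary \ref{rigid} gives the first statement. If $\chi'\equiv\pm\chi$, we take $k=\pm1$ and work over $\bz$.

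By proper base change, the groups $H^i(M\times_BT,\bz)$ and $H^i(M'\times_BT,\bz)$ become isomorphic after localization at each prime. They are finitely generated, so they are isomorphic.
\end{proof}

From now on $S=\p^2$ and $L=\mo_{\p^2}(d)$. For $d\leq2$ the map $\pi$ is an isomorphism, so we assume $d\geq3$. Let $c:\mc\ra B$ be the universal curve, which is a smooth variety. Put $e:=\chi+g-1$. We have two morphisms
\begin{equation}\label{ab}
Rc_*\bz\xrightarrow{\ \mathsf{b}\ }\mk_{\bz}\xrightarrow{\ \mathsf{a}\ }Rc_*\bz.
\end{equation}
The morphism $\mathsf{a}$ is the pullback by the rational map $x\mapsto\mo_C(ex)$. To define $\mathsf{b}$, take a smooth projective compactification over $B$ of $\pi^{-1}(B^{\circ})\times_B\mc$ which maps to $M$ and $\mc$, and extend the universal line bundle to it. Then pull back from $\mc$, multiply by the first Chern class of this line bundle, and push forward to $M$. Over a smooth curve these morphisms act as follows:
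\[\mathsf{a}=1\ \text{ and }\ \mathsf{b}=e\ \text{ on }H^0,\qquad\mathsf{a}=e\ \text{ and }\ \mathsf{b}=\pm1\ \text{ on }H^1.\]

\begin{lemma}\label{cong}
Let $\Lambda$ be $\bz$ or $\fp$. An endomorphism of $Rc_*\Lambda$ acts on $H^0$ and $H^1$ of a smooth fiber by scalars $s_0$ and $s_1$ with $s_0-s_1\in d\Lambda$.
\end{lemma}
\begin{proof}
As $\mc$ is smooth of dimension $N+1$, the endomorphisms are the classes in $H^{BM}_{2N+2}(\mc\times_B\mc,\Lambda)$, acting on smooth fibers as correspondences (see \cite[\S8.6]{CG}). The diagonal is irreducible of dimension $N+1$. Its complement is a $\p^{N-2}$-bundle over $(\p^2\times\p^2)\setminus\Delta$. It is smooth of dimension $N+2$, and its $H^2$ is generated by the hyperplane classes of the two planes and of $B$. So our group is generated by the diagonal and these three hyperplane sections. On $C\times C$ they restrict to $[\Delta_C]$, $d[pt\times C]$, $d[C\times pt]$ and $0$. The lemma holds for each of them.
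\end{proof}

\begin{thm}\label{dep}
We have $\mk_{\bz}\cong\mk'_{\bz}$ if and only if $\chi'\equiv\pm\chi\pmod d$.
\end{thm}
\begin{proof}
One direction is in Theorem \ref{indep}. Let $\alpha:\mk_{\bz}\ra\mk'_{\bz}$ be an isomorphism. The local system $\mathbb{V}_{\bc}$ is irreducible by Picard-Lefschetz theory. So $\alpha$ acts by a sign on $H^0$ and by a sign on $H^1$ of a smooth fiber. Let $\mathsf{a}'$ and $e'$ be defined by $\chi'$. The endomorphism $\mathsf{a}'\circ\alpha\circ\mathsf{b}$ of $Rc_*\bz$ has $s_0=\pm e$ and $s_1=\pm e'$. By Lemma \ref{cong}, $e'\equiv\pm e\pmod d$. Since $d$ divides $2(g-1)$, this gives $\chi'\equiv\pm\chi\pmod d$.
\end{proof}

For the last theorem we need the following well-known fact.

\begin{lemma}\label{nodal}
If $C_b$ is irreducible and nodal, then $H^*(\pi^{-1}(b),\bz)$ is torsion-free.
\end{lemma}
\begin{proof}
Let $C_b$ have $\delta$ nodes and geometric genus $\wg$. The sheaves which fail to be locally free exactly at $k$ given nodes form a stratum homeomorphic to $(S^1)^{2\wg}\times(\bc^*)^{\delta-k}$. So with coefficients in any field the cohomology of the fiber has dimension at most $4^{\wg}3^{\delta}$. By the local invariant cycle theorem (\cite[6.2.9]{BBD}), the rational cohomology surjects onto the local monodromy invariants of $\bigwedge^*\mathbb{V}_{\bq}$. The local monodromy lies in the group generated by the transvections in $\delta$ linearly independent, pairwise orthogonal vanishing cycles. Hence the invariants have dimension at least $4^{\wg}3^{\delta}$. So the dimension does not depend on the field.
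\end{proof}

\begin{thm}\label{dec}
For every prime $p>d$ we have $\mk_{\fp}[N]\cong\bigoplus_{i=0}^{2g}\IC(\bigwedge^i\mathbb{V}_{\fp})[-i]$. There is no such isomorphism if $p$ is odd and divides $d$.
\end{thm}
\begin{proof}
Let $p$ be an odd divisor of $d$. Then $p$ divides $g-1$, so it does not divide $e$. Suppose that the decomposition exists, and let $\varepsilon$ be the projector onto the term $i=0$. Then $\mathsf{a}\circ\varepsilon\circ\mathsf{b}$ has $s_0=e$ and $s_1=0$, which contradicts Lemma \ref{cong}. In the rest of the proof $p>d$.

\emph{Step 1: splitting $\mk_{\bz_p}$.} We construct two endomorphisms. Choose $k\equiv1\pmod d$ which is a primitive root modulo $p$. The first one is $\mu_k^*$, which acts by $k^i$ on $H^i$ of a smooth fiber.

Let $\theta$ be the theta class of a smooth fiber. The determinant of cohomology of $\mathbb{E}$, twisted by a K-class on $\p^2$ of rank $d$ and degree $-\chi$, gives a class in $H^2(M,\bz)$ restricting to $\pm d\theta$. Cup product with it is a morphism $\mk_{\bz}\ra\mk_{\bz}[2]$. Next, pull back by the rational map
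\[M\times_B\mc\dashrightarrow M,\qquad(\ml,x)\mapsto\ml(dx)\otimes\mo_{\p^2}(-1),\]
to a smooth model of the source, and push forward to the first factor. This is a morphism $\mk_{\bz}\ra\mk_{\bz}[-2]$. On a smooth fiber it is $d^2$ times the contraction with the class of the curve in its Jacobian, and this contraction is the dual Lefschetz operator of $\theta$ up to a sign. Our second endomorphism is the commutator $\sigma$ of these two morphisms. It acts on $H^i$ of a smooth fiber by $\pm d^3(i-g)$.

Let $R\subset\End(\mk_{\bz_p})$ be the $\bz_p$-algebra generated by $\mu_k^*$ and $\sigma$. Its action on $H^0,\dots,H^{2g}$ is a homomorphism $R\ra\bz_p^{2g+1}$. The eigenvalues of $\mu_k^*$ and $\sigma$ modulo $p$ determine $i$ modulo $p-1$ and modulo $p$. Since
\[2g=(d-1)(d-2)<p(p-1),\]
they determine $i$. By Nakayama's lemma the homomorphism is surjective. The algebra $R$ is finite over $\bz_p$, so the standard idempotents lift to orthogonal idempotents of $R$. Their sum is 1 by Theorem \ref{main}. We get
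\[\mk_{\bz_p}[N]=\bigoplus_{i=0}^{2g}P_i[-i],\qquad P_i|_{B^{\circ}}=\textstyle\bigwedge^i\mathbb{V}_{\bz_p}[N].\]

\emph{Step 2: the support conditions.} Let $P$ be one of the $P_i$ or one of their Verdier duals, and let $\overline{P}:=P\otimes\fp$. As $\mk_{\bz_p}$ is self-dual up to a shift, $P$ is a direct summand of a shift of $\mk_{\bz_p}$. By (\ref{ms}), $P\otimes\bq_p$ is an intermediate extension from $B^{\circ}$. To prove the same for all the $\overline{P}$, it is enough to show that
\begin{equation}\label{supp}
\mh^j(\overline{P})_b=0\quad\text{for }j\geq-\dim Z,
\end{equation}
for every irreducible closed $Z\subsetneq B$ and a general point $b\in Z$. We use descending induction on $\dim Z$. By the induction hypothesis for $P$ and its dual, $\overline{P}$ is perverse on $B'\setminus Z$.

Suppose that we are in case (B) of Proposition \ref{cases} with $m=1$. Then $Z$ is a family of integral plane curves of geometric genus $\wg$ and of dimension $3d+\wg-1$. By a theorem of Zariski its general member is nodal (see \cite[\S2]{CH}). By Lemma \ref{nodal} the stalk $P_b$ has torsion-free cohomology. So (\ref{supp}) follows from the same property of $P\otimes\bq_p$.

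In the other cases take the function $f$ of Proposition \ref{cases} (A) or of Proposition \ref{key}. We claim that, at a general point $b$ of $Z\cap B'$,
\begin{equation}\label{phi}
\mh^j(\phi_f\overline{P})_b=0\quad\text{for }j\geq-\dim Z.
\end{equation}
In case (A) we have $\phi_f\overline{P}=0$. In case (B), the complex $\phi_fP\otimes\bq_p$ is perverse, so it is a direct summand of a perverse cohomology sheaf of $\phi_f\mk_{\bq_p}$. By Proposition \ref{key} it is strict along $Z$, and the stalk $(\phi_fP)_b$ has torsion-free cohomology. This gives (\ref{phi}).

Finally $\psi_f\overline{P}$ is perverse by (V1), since $\{f\neq0\}$ is disjoint from $Z$. So its stalk at a general point of $Z\cap B'$ vanishes in degrees $>-\dim Z$. The triangle (\ref{tri}) gives an exact sequence
\[\mh^j(\phi_f\overline{P})_b\ra\mh^j(\overline{P})_b\ra\mh^{j+1}(\psi_f\overline{P})_b,\]
whose outer terms vanish for $j\geq-\dim Z$. This proves (\ref{supp}) and the theorem.
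\end{proof}

\end{document}
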